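# Uniform-in-N hypocoercivity and uniform-in-time propagation of chaos for the three-dimensional Coulomb plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ kinetic Langevin particles on $\mathbb T^3$ with the unregularized repulsive Coulomb interaction in the mean-field scaling. For every coupling strength and every friction, the relative entropy of any exchangeable law decays exponentially, with constants independent of $N$. We deduce uniform-in-time propagation of chaos for the three-dimensional Vlasov–Poisson–Fokker–Planck equation, and exponential relaxation of this equation for arbitrarily large data.

## 1. Results

Let $g$ be the Coulomb kernel of $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, defined by $-\Delta g=4\pi(\delta_0-1)$ and $\int g=0$. The function $g-1/|x|$ is smooth near $0$. For $\beta,\gamma>0$ consider
$$dX=V\,dt,\qquad dV=-\nabla U(X)\,dt-\gamma V\,dt+\sqrt{2\gamma}\,dB,\qquad U(x)=\frac\beta N\sum_{i<j}g(x_i-x_j).\tag{1.1}$$
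Any temperature reduces to this form by rescaling.

Write $\Gamma$ for the standard Gaussian law in any dimension. The invariant measure is $M=\mu\otimes\Gamma$, where $\mu=Z^{-1}e^{-U}dx$. Let $P_t$ be the semigroup, $F_t$ the law at time $t$, $F_t^{(k)}$ its $k$-particle marginal, and $H$ the relative entropy. Put $m_\infty=dx\otimes\Gamma$ on $\mathbb T^3\times\mathbb R^3$. A function is *symmetric* if it is invariant under permutations of the particles.

**Theorem 1.** For all $\beta,\gamma>0$ there are $\tau,C<\infty$ such that the following hold for every $N\ge2$.

(a) $\|P_\tau\phi\|_{L^4(M)}\le\|\phi\|_{L^2(M)}$ for all symmetric $\phi$.

(b) For every exchangeable $F_0$, all $t\ge0$ and all $k\le N$,
$$H(F_t|M)\le 2^{1-t/\tau}H(F_0|M),\qquad H(F_t^{(k)}|m_\infty^{\otimes k})\le \frac{Ck}N\big(1+2^{-t/\tau}H(F_0|M)\big).$$

(c) $\mathrm{Ent}_\mu(\phi^2)\le C\int|\nabla\phi|^2d\mu$ for all smooth symmetric $\phi(x)$.

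The mean-field limit of (1.1) is the Vlasov–Poisson–Fokker–Planck equation
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\gamma\nabla_v\cdot(vf+\nabla_vf),\qquad E=-\beta\nabla g*\varrho,\quad \varrho=\int f\,dv.\tag{1.2}$$
Its free energy is $\mathcal F(f)=H(f|m_\infty)+\frac\beta2\int\varrho\,g*\varrho\ge H(f|m_\infty)$.

**Theorem 2.** Let $\beta,\gamma>0$, and let $f_0$ be a probability density with $f_0/m_\infty$ bounded. Then (1.2) has a unique global solution with $f/m_\infty\in L^\infty_{\rm loc}([0,\infty);L^4(m_\infty))$. Moreover:

(a) $\mathcal F(f_t)\le2^{1-t/\tau}\mathcal F(f_0)$, where $\tau$ is as in Theorem 1 and so does not depend on $f_0$.

(b) If $F_0=f_0^{\otimes N}$, then for every bounded continuous $\phi$,
$$\lim_{N\to\infty}\ \sup_{t\ge0}\ \mathbb E\Big|\frac1N\sum_i\phi(X_i(t),V_i(t))-\int\phi f_t\Big|=0 .$$

### Previous results

*Regular interactions.* Guillin and Monmarché [GM] proved $N$-uniform entropy decay, uniform-in-time propagation of chaos and relaxation of the limit equation. They assume bounded Hessians and a smallness condition, and explicitly exclude singular potentials. Smallness has since been replaced by conditions on the free energy [CLRW, Mo]. The recent entropy methods of [Lu, LL1, LL2] require a convex or semiconvex potential, and the Coulomb potential is neither.

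*Singular kinetic systems.* Exponential ergodicity is known with constants that depend on $N$ [LM, BGH].

*Overdamped Coulomb gases.* In dimension three, uniform Poincaré and log-Sobolev inequalities are known at weak coupling [BM, GLNW]. The condition of [GLNW] allows $\beta$ up to about $0.84$. All temperatures have been reached in dimension two [R].

*The mean-field limit.* For three-dimensional Coulomb forces without cutoff, it was proved for short times in [FW], building on [BJS]. It was then proved on every finite interval, for the frictionless model, in [JW].

*The limit equation.* Exponential relaxation is known for small data or weak coupling [HJ, HT]. Obtaining a rate for large data in dimensions two and three is called a long-standing open question in [ADLT], where it is posed with a confining potential. Theorem 2(a) answers the periodic three-dimensional version.

To my knowledge, Theorem 1(a,b) and Theorem 2(b) are new even for small $\beta$. The constant $\tau$ is not explicit, and no rate in $N$ is claimed in Theorem 2(b).

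### Method

We treat time as one more space variable. The velocity moments of a solution then form a positive matrix field obeying a static force balance, as in Serre's work [S]. Following Lu [Lu], we test this balance against an optimal transport map.

The main new point is a substitute for convexity. *The optimal map of an exchangeable law is monotone in the relative position of each pair of particles.* Hence the singular repulsion has a favourable sign, up to an error controlled by the energy. A virial estimate at a configuration-dependent scale then bounds the energy. This gives a space-time entropy inequality with an $O(1)$ defect (§4), which we turn into hyperboundedness (§5) and then tighten (§6).

## 2. Preliminaries

Constants $C,c$ depend only on $\beta,\gamma$ and indicated parameters, never on $N$. We write $x_{ij}$ for the shortest representative of $x_i-x_j$, and $\pi_x=\frac1N\sum\delta_{x_i}$. For matrices, $\|A\|$ is the operator norm, $|A|$ is the Hilbert–Schmidt norm and $A:B=\mathrm{tr}(A^TB)$. We use the Gaussian log-Sobolev inequality and the dimension-free Talagrand inequality on unit tori [BGL].

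### Splitting the kernel

Let $\eta$ be the convolution square of a smooth radially nonincreasing bump. Choose it positive exactly on the open unit ball, with $\int_0^\infty\eta(se_1)ds=1$. Then $1/|x|=\int_0^\infty\eta(x/s)s^{-2}ds$. For small $\epsilon$ and $0\le r\le\epsilon$ put
$$g_{r,\epsilon}(x)=\int_r^\epsilon\eta(x/s)\frac{ds}{s^2},\qquad g_\epsilon=g_{0,\epsilon},\qquad g^\epsilon=g-g_\epsilon .$$
The function $g_{r,\epsilon}$ is radially nonincreasing, and
$$|\nabla^kg_{r,\epsilon}(x)|\le \frac{C\,1_{|x|\le\epsilon}}{(|x|+r)^{1+k}}\quad(k\le2),\qquad g_{r,4\epsilon}(x)\ge \frac{c\,1_{|x|\le\epsilon}}{|x|+r}.\tag{2.1}$$
The function $g^\epsilon$ is smooth, and $\hat g^\epsilon(k)\ge0$ for $k\ne0$.

For even $f$ set $\mathcal U[f]=\frac1N\sum_{i<j}(f(x_{ij})-\int f)$. Its terms are orthogonal, so $\|\mathcal U[f]\|_{L^2(dx)}\le\|f\|_2$. We have
$$U=U_\epsilon+\beta Q^\epsilon-C_\epsilon,\qquad U_\epsilon=\beta\,\mathcal U[g_\epsilon],\qquad Q^\epsilon=\frac N2\sum_{k\ne0}\hat g^\epsilon(k)|\hat\pi_x(k)|^2 .\tag{2.2}$$
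By Cauchy–Schwarz, $|\nabla Q^\epsilon|^2\le C_\epsilon Q^\epsilon$.

### Matrix inequalities

Let $\omega(s)=\sqrt{1+s^2}-1$. It is convex and comparable to $\min(s^2,|s|)$. For positive definite $n\times n$ matrices define the convex function
$$J(\Theta)=\mathrm{tr}(\Theta-I)-\log\det\Theta\ \ge\ c\,\mathrm{tr}\,\omega(\Theta-I).$$
For symmetric matrices $A,B$ and $\delta>0$,
$$|A:B|\le\delta|B|^2+C(\delta^{-1}+\|B\|)\,\mathrm{tr}\,\omega(A),\tag{2.3}$$
$$\Theta:B\le2\,\mathrm{tr}B+C\|B\|J(\Theta)\quad\text{if }B\ge0.\tag{2.4}$$
To see these, diagonalize $A$, respectively $\Theta-I$, and separate the eigenvalues of modulus at most $1$ from the others. In particular $\|\Theta\|\le2+CJ(\Theta)$.

For $G>0$ and $K\ge1$, the inequality $\mathrm{tr}(\Theta G)\ge K(n+\log\det(\Theta G/K))$ gives
$$\Theta:(G-I)\ge\log\det G-J(\Theta),\qquad \Theta:(G-I)\ge K\log\det G-C_K(n+J(\Theta)).\tag{2.5}$$

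### Entropy estimates

Let $\Omega_T=(\mathbb R/T\mathbb Z)\times\mathbb T^{3N}$, of dimension $n=3N+1$, with uniform probability $\lambda$. For a bounded probability density $\rho$ with respect to $\lambda$, write $\mathbb E$ for expectation and $\mathcal H=\mathcal H(\rho)=\int\rho\log\rho\,d\lambda$. Recall the entropy inequality $\mathbb E S\le\mathcal H+\log\int e^Sd\lambda$.

Sums over $r$ run over $r=1,\frac12,\frac14,\dots$. Define
$$\ell_i(r)=\frac{\#\{j\ne i:|x_{ij}|\le r\}}{Nr},\qquad \Phi_i=\frac1N\sum_{j\ne i}\frac1{|x_{ij}|}\le2\sum_r\ell_i(r),\qquad \mathcal W=\mathbb E\sum_i(\Phi_i-L)_+ .$$
Here $L$ is an absolute constant, fixed in §4, Step 3. Let $n_i$ be the number of dyadic $r\le1$ with $\ell_i(r)>20r^{1/4}$.

**Lemma 3.**

(a) Let $\kappa$ map $\mathbb T^3$ into a Hilbert space, with mean zero and $\|\kappa\|\le\sigma$. For any index set $I$,
$$N\,\mathbb E\Big\|\frac1N\sum_{j\in I}\kappa(x_j)\Big\|^2\le C\sigma^2(\mathcal H+1).$$

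(b) Let $\kappa(x,y)=\kappa(y,x)$ have mean zero in each variable, with $|\kappa|\le A/|x-y|$ and $\sup_y\|\kappa(\cdot,y)\|_2\le\sigma$. For $\delta>0$,
$$\mathbb E\Big|\frac1N\sum_{i<j}\kappa(x_i,x_j)\Big|\le A\mathcal W+(\delta+C_{\delta,A}\sigma^2)(\mathcal H+1).$$

(c) $\mathbb E\sum_in_i\le C(\mathcal H+1)$.

(d) $\int e^{-2U_\epsilon}dx\le C$ uniformly for small $\epsilon$. Also $1\le Z\le C$ and $\|\mu\|_{L^2(dx)}\le C$.

Bounds like (d) are due to Duerinckx–Jabin and Wang–Zhao; see [GLNW].

*Proof.* (a) By [P], $\lambda(\|\sum_I\kappa(x_j)\|\ge s)\le2e^{-s^2/(2N\sigma^2)}$. Apply the entropy inequality.

For the other parts, let $f_i(y)$ be bounded above and depend also on $x_1,\dots,x_{i-1}$. Then
$$S=\sum_i\Big(f_i(x_i)-\log\int e^{f_i}dy\Big)$$
satisfies $\int e^Sd\lambda=1$. So $\mathbb ES\le\mathcal H$, and the maximum of two such sums has expectation at most $\mathcal H+\log2$.

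(b) Put $k_i(y)=\frac1N\sum_{j<i}\kappa(y,x_j)$ and $f_i^\pm=\delta^{-1}\min(\pm k_i,AL)$. Then
$$\pm k_i(x_i)\le\delta f_i^\pm(x_i)+A(\Phi_i-L)_+ .$$
Since $\int k_i=0$, we have $\log\int e^{f_i^\pm}\le C_{\delta,A}\|k_i\|_2^2$. Conclude by (a) in $L^2(\mathbb T^3)$.

(c) Let $\ell_i^<(r)$ count only indices $j<i$. By reversing the order, it suffices to treat $\ell_i^<$ with threshold $10r^{1/4}$. Regard $\ell_i^<(r)$ as a function of $y=x_i$, and let $S_{i,r}$ be the set of $y$ where it exceeds the threshold.

Its Lebesgue mean over the other variables is at most $5r^2$. Part (a) with $\sigma^2=5r$ and Chebyshev's inequality give $\mathbb E|S_{i,r}|\le Cr^{1/2}(\mathcal H+1)/N$. If $y$ lies in $\nu_i(y)$ of these sets, then
$$2^{\nu_i/4}\le1+2\sum_rr^{-1/4}1_{S_{i,r}}.$$
Take $f_i=\frac{\log2}4\nu_i$, truncated at a level tending to infinity.

(d) For $\kappa=g_\epsilon(x-y)-\int g_\epsilon$ we have $-k_i\le1$ and $\sigma^2\le C\epsilon$. Taking $f_i=-4\beta k_i$ gives $-4\mathbb EU_\epsilon\le\mathcal H+C\epsilon(\mathcal H+1)$. The choice $\rho\propto e^{-2U_\epsilon}$ proves the first claim. The others follow from (2.2) and Jensen's inequality. ∎

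## 3. Balanced triples and the transport estimate

**Definition.** A triple $(\rho,\Theta,b)$ on $\Omega_T$ is *$U$-balanced* if:

- $\rho$ is a symmetric probability density and $\rho e^U$ is bounded;
- $\Theta$ is a field of positive definite $n\times n$ matrices, bounded with bounded inverse;
- $b\in L^2(\rho;\mathbb R^n)$;
- for all smooth $u:\Omega_T\to\mathbb R^n$,
$$\mathbb E\big[\Theta:\nabla u-\nabla U\cdot u+b\cdot u\big]=0.\tag{3.1}$$

The boundedness assumptions are only qualitative. We define $U_\epsilon$-balanced triples in the same way. The component of $u$ belonging to particle $i$ is $u_i\in\mathbb R^3$. The time component is zero when it is not specified.

Since $\rho$ vanishes to infinite order at collisions, (3.1) extends to bounded fields that are locally Lipschitz away from collisions and whose gradients blow up polynomially.

**Transport fields.** Let $\rho^s=e^{s\Delta}\rho$, which is smooth and positive. By [CE], the optimal map from $\rho^s$ to $\lambda$ is a smooth diffeomorphism $\mathrm{id}+\nabla\varphi$, with $\varphi$ periodic, $\nabla^2\varphi>-I$ and $\det(I+\nabla^2\varphi)=\rho^s$. By uniqueness, $\varphi$ is symmetric. Put $u^s=e^{s\Delta}\nabla\varphi$.

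Let $u$ be either $\nabla\varphi$ or $u^s$. Apply the monotonicity of $\mathrm{id}+u$ to a point and to its image under the exchange of $x_i$ and $x_j$. This gives the key inequality
$$x_{ij}\cdot(u_i-u_j)\ge-|x_{ij}|^2.\tag{3.2}$$
Periodicity and $\nabla u\ge-I$ bound each spatial coordinate of $u$ by $1$, and the time coordinate by $T$. Also $\mathbb E|u^s|^2\le W_2^2(\rho,\lambda)$.

Apply (2.5) to the matrix $e^{s\Delta}(\rho\Theta)/\rho^s$ and use the convexity of $J$. We obtain
$$\mathbb E[\Theta:\nabla u^s]\ge\mathcal H(\rho^s)-\mathbb EJ(\Theta),\qquad \mathbb E[\Theta:\nabla u^s]\ge K\mathcal H(\rho^s)-C_K(N+\mathbb EJ(\Theta)).\tag{3.3}$$
Moreover $\mathcal H(\rho^s)\uparrow\mathcal H$ as $s\downarrow0$.

**Proposition 4.** Let $\epsilon$ be small, $N\ge N_0(\epsilon)$ and $r=N^{-2/3}$. Every $U_\epsilon$-balanced triple satisfies
$$\mathcal H\le2\,\mathbb EJ(\Theta)+2\limsup_{s\to0}\mathbb E|b\cdot u^s|+C\,\mathbb E\big(|\mathcal U[g_{r,4\epsilon}]|+|\mathcal U[g_{4r}]|\big)+C\sqrt\epsilon .$$
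No constant depends on $T$.

*Proof.* By (3.1) and (3.3), it suffices to bound $\limsup_s\mathbb E[\nabla U_\epsilon\cdot u^s]$ by the last two terms plus $C\sqrt\epsilon\,\mathcal H$. Write $g_\epsilon=g_r+p$ with $p=g_{r,\epsilon}$.

*The smallest scales.* By (3.2) and (2.1),
$$\nabla g_r(x_{ij})\cdot(u^s_i-u^s_j)\le|x_{ij}||\nabla g_r(x_{ij})|\le Cg_{4r}(x_{ij}).$$
So $g_r$ contributes at most $C(\mathbb E\,\mathcal U[g_{4r}]+Nr^2)$, and $Nr^2=N^{-1/3}$.

Since $p$ is smooth and $\nabla\varphi$ is bounded, the contribution of $p$ is $\beta\mathcal R+o(1)$ as $s\to0$, where
$$\mathcal R=\frac1N\sum_{i<j}\int\nabla p(x_{ij})\cdot w_{ij}\,\rho^sd\lambda,\qquad w_{ij}=\nabla_i\varphi-\nabla_j\varphi .$$

*A pointwise inequality.* Put $q=g_{r,4\epsilon}$ and $a(y)=(|y|+r)^{-1}1_{|y|\le8\epsilon}$. Choose an absolute constant $A$ with $|x||\nabla p(x)|\le Aq(x)$, and set $P=p+Aq$. If $x\cdot w\ge-|x|^2$ and $y=x+w$ in $\mathbb T^3$, then
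$$\nabla p(x)\cdot w\le A\big(q(x)-q(y)\big)+\nabla P(y)\cdot w+Ca(y)\,\omega\Big(\frac{|w|}{|y|+r}\Big).\tag{3.4}$$
If $|w|\le(|y|+r)/4$, this is Taylor's formula together with (2.1). Otherwise, the left side is at most $Aq(x)$, and the last term dominates $Aq(y)+|\nabla P(y)||w|$.

*Passing to the uniform measure.* Let $\mathrm{id}+\nabla\psi$ be the inverse transport map, and $B=\nabla^2\psi>-I$. Since $\int\mathrm{tr}B\,d\lambda=0$,
$$\mathcal H\ge\mathcal H(\rho^s)=\int J(I+B)\,d\lambda\ge c\int\mathrm{tr}\,\omega(B)\,d\lambda.\tag{3.5}$$

Let $\iota_{ij}:\mathbb R^3\to\mathbb R^n$ be the isometry placing $\xi/\sqrt2$ in slot $i$ and $-\xi/\sqrt2$ in slot $j$. Put $B_{ij}=\iota_{ij}^TB\iota_{ij}$. As a function of the image point, $w_{ij}=-(\nabla_i-\nabla_j)\psi$. Integration by parts gives
$$\int\nabla P(y_{ij})\cdot w_{ij}\,d\lambda=\int P_0(y_{ij})\,\mathrm{tr}B_{ij}\,d\lambda,\qquad P_0=P-\textstyle\int P .$$

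Next write $y_i=z+y/2$ and $y_j=z-y/2$, and freeze all variables except $y$. By symmetry, $w_{ij}$ is an *odd* function of $y$. Its derivative is $-B_{ij}$. It has mean zero on each ball $\{|y|\le R\}$, so on that ball
$$|w_{ij}(y)|\le C\int_{|y'|\le R}\|B_{ij}(y')\|\,|y-y'|^{-2}dy'.$$
By Jensen's inequality,
$$\int_{|y|\le R}\omega(|w_{ij}|/R)\,dy\le C\int_{|y|\le R}\omega(\|B_{ij}\|)\,dy .$$
Divide by $R$ and sum over $R=8\epsilon2^{-k}\ge r$. This gives
$$\int a(y)\,\omega\Big(\frac{|w_{ij}|}{|y|+r}\Big)dy\le C\int a(y)\,\omega(\|B_{ij}\|)\,dy .$$
Convexity of $\omega$ also gives $\omega(\|B_{ij}\|)\le\mathrm{tr}(\iota_{ij}^T\omega(B)\iota_{ij})$.

Define $\mathsf L[f]=\frac1N\sum_{i<j}f(y_{ij})\iota_{ij}\iota_{ij}^T$. Summing (3.4) over pairs, we obtain
$$\mathcal R\le A\int\mathcal U[q]\rho^sd\lambda+\int\big(\mathsf L[P_0]:B+C\,\mathsf L[a]:\omega(B)\big)d\lambda.\tag{3.6}$$
The first term converges to $A\,\mathbb E\,\mathcal U[q]$. It remains to estimate the second.

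*Typical configurations.* We have $\|\mathsf L[f]\|\le\max_i\frac1N\sum_{j\ne i}|f(y_{ij})|$. By orthogonality, $\int|\mathsf L[P_0]|^2d\lambda\le C\|P_0\|_2^2\le C\epsilon$.

On the set where $\max_i\frac1N\sum_{j\ne i}a(y_{ij})\le\epsilon$, both $\mathsf L[P_0]$ and $\mathsf L[a]$ have norm at most $C\epsilon$. By (2.3) with $\delta=\epsilon^{-1/2}$ and (3.5), this set contributes at most $C\sqrt\epsilon(\mathcal H+1)$.

*The remaining configurations.* Take $\tilde a=Cg_{r,32\epsilon}\ge a$ and
$$\zeta=\sum_i\exp\Big(r\sum_{j\ne i}\tilde a(y_{ij})-\epsilon Nr\Big).$$
Then $\zeta\ge1$ on the remaining set, and $|\nabla\zeta|\le CNr^{-1}\zeta$. Since $r\tilde a\le C$ and $\int\tilde a\le C\epsilon^2$, we have $\int\zeta\,d\lambda\le Ne^{-\epsilon Nr/2}$.

Because $B>-I$, the second integrand in (3.6) is at most $Cr^{-1}(2n+\Delta\psi)$, a positive function. So the remaining set contributes at most
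$$\frac Cr\int\zeta\,(2n+\Delta\psi)\,d\lambda=\frac Cr\int(2n\zeta-\nabla\zeta\cdot\nabla\psi)\,d\lambda\le N^Ce^{-\epsilon N^{1/3}/2}.$$
Only the spatial coordinates of $\nabla\psi$ occur here, and they are bounded by $1$. The last quantity is at most $\sqrt\epsilon$ for large $N$. ∎

## 4. The static inequality

In this section $T=1$. Put
$$[b]=\min(|b|^2,\sqrt N|b|),\qquad \mathcal D=\mathbb E\big(J(\Theta)+[b]\big).$$
If $|u|\le A\sqrt N$, then
$$|b\cdot u|\le\delta|u|^2+(\delta^{-1}+A)[b].\tag{4.1}$$

**Theorem 5.** Every $U$-balanced triple on $\Omega_1$ satisfies $\mathcal H+\mathcal W+\mathbb E|U|\le C(\mathcal D+1)$.

We first prove a virial estimate. Its multiplier is a localized interaction-Morawetz field. The unlocalized field appears in [LM].

**Lemma 6.** Let $R:\mathbb T^{3N}\to(0,\frac1{20}]$ be Lipschitz with $|\nabla R|\le N^{-1/2}$, and put $\vartheta_i=\ell_i(5R)$. Suppose the triple is $U$-balanced and $\max_i\vartheta_i\le\theta\le4$ holds $\rho$-almost everywhere. Then
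$$\mathcal M:=\mathbb E\sum_i\sum_{r\le R}\ell_i(r)^2\le C\Big(\mathbb E\sum_i\vartheta_i+\theta\mathcal W+\mathcal D+1\Big).$$

*Proof.* Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put $e_R(y)=\chi(|y|/R)\,y/|y|$, with $e_R(0)=0$. Then $\nabla e_R\ge-CR^{-1}1_{|y|\le3R}I$. We test (3.1) with
$$u_i=\frac1N\sum_ke_R(x_{ik}),\qquad |u_i|\le\min(1,5R\vartheta_i).$$

With $R$ frozen, $\nabla u\ge-C\,\mathsf L[R^{-1}1_{|\cdot|\le3R}]$. This matrix $\mathsf L$, evaluated at $x$, has norm at most $C$ and trace at most $C\sum\vartheta_i$. The variation of $R$ adds the rank-one matrix $\partial_Ru\otimes\nabla R$. Its norm is at most $C$, since $|\partial_Ru_i|\le C\vartheta_i$. By (2.4) and (4.1),
$$\mathbb E[-\nabla U\cdot u]\le C\Big(\mathbb E\sum_i\vartheta_i+\mathcal D+1\Big).$$

Now write $-\nabla g(y)=y|y|^{-3}1_{|y|\le2R}+O(1/(R|y|))$. The error contributes at most $C\sum\vartheta_i\Phi_i$ in absolute value to $-\nabla U\cdot u$. The main part is
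$$\frac\beta{N^2}\sum_{i<j,\ |x_{ij}|\le2R}\ \sum_k\frac{x_{ij}}{|x_{ij}|^3}\cdot\big(e_R(x_{ik})-e_R(x_{jk})\big).$$
By the lower bound on $\nabla e_R$, its negative terms sum to at least $-C\sum\vartheta_i\Phi_i$.

Suppose $x_{ij}$ is a longest side of the triangle $ijk$. Then the summand is at least $\frac12|x_{ij}|^{-2}$. This is clear for $k\in\{i,j\}$. Otherwise the angle $\alpha$ at $k$ is at least $\pi/3$, and
$$x_{ij}\cdot\big(e_R(x_{ik})-e_R(x_{jk})\big)=(|x_{ik}|+|x_{jk}|)(1-\cos\alpha).$$

On the other hand, expanding the squares gives
$$\sum_i\sum_{r\le R}\ell_i(r)^2\le \frac C{N^2}\sum\mathrm{diam}\{x_i,x_j,x_k\}^{-2},$$
where the sum is over triples with $j,k\ne i$ and diameter at most $2R$. Thus the positive terms dominate the left side, up to a constant. Finally, $\mathbb E\sum\vartheta_i\Phi_i\le L\,\mathbb E\sum\vartheta_i+\theta\mathcal W$. ∎

We shall combine Lemma 6 with Lemma 3(c) and the following elementary bound, valid for all $A>0$:
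$$\sum_{r\le R}\ell_i(r)\le CR^{1/4}+An_i+A^{-1}\sum_{r\le R}\ell_i(r)^2.\tag{4.2}$$

*Proof of Theorem 5.* By Lemma 3(b), it suffices to bound $\mathcal H+\mathcal W$. We say that a triple is *carried by* $O\subset\mathcal P(\mathbb T^3)$ if $\pi_x\in O$ holds $\rho$-almost everywhere.

**Step 1: every $U$-balanced triple satisfies $\mathcal H+\mathcal W\le C(N+\mathcal D)$.**

Use Lemma 6 with $R=1/20$ and $\theta=4$, and (4.2) with $A$ large. This gives $\mathcal W\le C(N+\mathcal H+\mathcal D)$.

By (3.2) and the boundedness of $u^s_i$, we have $\nabla U\cdot u^s\le C\sum\Phi_i$. The second inequality of (3.3) then gives
$$K\mathcal H\le C\mathcal W+C_K(N+\mathcal D).$$
Take $K$ large. This proves the claim, and hence the theorem for bounded $N$. From now on $N$ is large.

**Step 2: every $m\in\mathcal P(\mathbb T^3)$ other than $dx$ has a neighbourhood $O$ such that triples carried by $O$ satisfy $\mathcal D\ge c_mN$ for large $N$.**

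Suppose not. Then there is a sequence with $N\to\infty$, $\mathcal D=o(N)$, and $\pi_x\to m$ uniformly on the supports. By Step 1, $\mathcal H+\mathcal W\le CN$, so $\mathbb E|x_{12}|^{-1}\le C$. Test (3.1) with $u_i=\xi(x_i)$ for a smooth field $\xi$. By (2.3) and (4.1),
$$\int\mathrm{div}\,\xi\,dm=\frac\beta2\lim\mathbb E\big[\nabla g(x_{12})\cdot(\xi(x_1)-\xi(x_2))\big].\tag{4.3}$$

We first show that $m\in L^{3/2}$, by Serre's argument [S]. If $\varphi$ is periodic with $\nabla^2\varphi\ge-I$, then (4.3) with $\xi=\nabla\varphi$ gives $\int\Delta\varphi\,dm\le C$. The same bound holds for $m^s=e^{s\Delta}m$, by smoothing $\varphi$.

Put $Y=\int(m^s)^{3/2}$ and solve $\det(I+\nabla^2\varphi)=(m^s)^{3/2}/Y$. The arithmetic–geometric mean inequality gives $3+\Delta\varphi\ge3(m^s)^{1/2}Y^{-1/3}$. Hence $Y^{2/3}\le C$, and $m\in L^{3/2}$.

By Hölder's inequality,
$$\theta(R):=R+R^{-1}\sup_ym(B(y,6R))\longrightarrow0\quad\text{as }R\to0 .$$
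For fixed $R$ and large $N$ we have $\vartheta_i\le\theta(R)$. Lemma 6 and (4.2) with $A=\theta(R)^{1/2}$ give
$$\limsup\mathbb E\big[|x_{12}|^{-1}1_{|x_{12}|\le R/2}\big]\le C\big(R^{1/4}+\theta(R)^{1/2}\big).$$
We may therefore pass to the limit in (4.3).

Put $\Psi=g*m$. Then $\nabla\Psi\in L^3$, and the limit equation is $\nabla m=-\beta m\nabla\Psi\in L^1$. For $f=m/(1+m)$ it follows that
$$0\ge\int\nabla f\cdot\nabla\Psi=4\pi\int(f-\tfrac12)(m-1).$$
The last integrand is positive unless $m=1$. So $m=dx$, a contradiction.

**Step 3: triples carried by a small neighbourhood $O$ of $dx$ satisfy $\mathcal H+\mathcal W\le C(\mathcal D+1)$.**

*(i) Entropy.* The triple $(\rho,\Theta,b-\beta\nabla Q^\epsilon)$ is $U_\epsilon$-balanced. Apply Proposition 4, using (4.1), the bound $W_2^2(\rho,\lambda)\le C\mathcal H$, and Lemma 3(b) with $\sigma^2\le C\epsilon$. For a sufficiently small $\epsilon$, now fixed, we get
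$$\mathcal H\le C(\mathcal D+1+\mathcal W+\mathbb EQ^\epsilon).$$
It remains to prove that for every $\delta>0$, if $O$ is small and $N$ is large, then
$$\mathcal W+\mathbb EQ^\epsilon\le\delta(\mathcal H+\mathcal W)+C_\delta(\mathcal D+1).\tag{4.4}$$

*(ii) Long waves.* Let $e(y)$ be $\cos(2\pi k\cdot y)$ or $\sin(2\pi k\cdot y)$ with $k\ne0$, and put $X=\int e\,d\pi_x$. Test (3.1) with the gradient field $u_i=-X\nabla e(x_i)$. It satisfies
$$\mathrm{div}\,u\ge NX^2-C_k,\qquad\|\nabla u\|\le C_k,\qquad|u|^2+|\nabla u|^2\le C_k(NX^2+1).$$
The kernel
$$\kappa(x,y)=\nabla g(x-y)\cdot(\nabla e(x)-\nabla e(y))-4\pi(e(x)+e(y))$$
has mean zero in each variable, and $|\kappa|\le C_k/|x-y|$. Moreover
$$-\nabla U\cdot u=4\pi\beta(N-1)X^2+\frac{\beta X}N\sum_{i<j}\kappa(x_i,x_j).$$
By (2.3), (4.1) and Lemma 3(b),
$$\mathbb E[NX^2]\le C_k\sup_O|X|\,(\mathcal H+\mathcal W)+C_k(\mathcal D+1).$$
Use this for finitely many modes. For the others use Lemma 3(a) and $\sum_{k\ne0}\hat g^\epsilon(k)<\infty$. This bounds $\mathbb EQ^\epsilon$ as required in (4.4).

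*(iii) Clusters.* Let $\mathcal G$ be the set of configurations such that $\pi_x(B(y,s))\le C_0s^3$ for all $y$ and all $s\ge N^{-1/5}$. For an absolute $C_0$, Chernoff's bound on dyadic cubes gives $\lambda(\mathcal G)\to1$. Put
$$d(x)=N^{-1/2}\big(1+\mathrm{dist}(x,\mathcal G)\big)\le2 .$$
Talagrand's inequality, applied to $\rho$ and to $\lambda(\cdot\,|\,\mathcal G)$, gives $\mathbb E[Nd^2]\le C(\mathcal H+1)$.

The set $\mathcal G$ is permutation invariant and contains asymptotically equidistributed configurations. Hence $d(x)\le W_2(\pi_x,dx)+o(1)$. So $d$ is as small as we wish on the support of $\rho$.

Compare $x$ with an almost nearest point of $\mathcal G$. At most $Nd^2/s^2$ particles move by more than $s$. Thus $\pi_x(B(y,s))\le Cs^3$ for $s\ge d^{2/5}$, and therefore
$$\ell_i(r)\le C(r^2+d^{6/5}/r)\qquad\text{for all }r>0.$$

Fix $\theta\le1/40$ and take $R=\theta d$. Let $r(x)$ be the dyadic number in $[5R,10R)$. If $d$ is small in terms of $\theta$, then
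$$\vartheta_i\le2\ell_i(r(x))\le\theta,\qquad \sum_{r>R}\ell_i(r)\le C_1,$$
with $C_1$ absolute. By (4.2), there is an absolute constant $L$ such that
$$\mathcal W\le CA(\mathcal H+1)+2A^{-1}\mathcal M\qquad\text{for all }A>0.\tag{4.5}$$
This fixes $L$.

To bound $\mathbb E\sum\vartheta_i$, put $S_r=\sum_i\min(1,\ell_i^<(r)/\theta)$. On the support of $\rho$ we have $\sum\vartheta_i\le4\theta S_{r(x)}$. Integrating one particle at a time gives $\int e^{S_r}d\lambda\le e^{10Nr^2/\theta}$. Hence
$$\int\sum_{r\ge\theta N^{-1/2}}\exp\big(S_r-11Nr^2/\theta^2\big)\,d\lambda\le C .$$
The entropy inequality gives $\mathbb ES_{r(x)}\le\mathcal H+C+C\,\mathbb E[Nd^2]\le C(\mathcal H+1)$.

Lemma 6 now yields $\mathcal M\le C\theta(\mathcal H+\mathcal W)+C(\mathcal D+1)$. Take $A=\sqrt\theta$ in (4.5) and then $\theta$ small. This completes the proof of (4.4).

**Step 4: gluing.** By Steps 1–3, the compact space $\mathcal P(\mathbb T^3)$ has a finite open cover $(O_a)$ such that the theorem holds for triples carried by any one $O_a$. Choose smooth functions $\chi_a\ge0$ of finitely many Fourier coefficients, supported in $O_a$, with $\sum\chi_a^2=1$. As functions of $x$, they satisfy $|\nabla\chi_a|\le CN^{-1/2}$.

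Put $p_a=\mathbb E\chi_a^2$. When $p_a>0$, the triple
$$\big(\chi_a^2\rho/p_a,\ \Theta,\ b+2\Theta\nabla\chi_a/\chi_a\big)$$
is $U$-balanced and carried by $O_a$. Since $\chi_a^2[2\Theta\nabla\chi_a/\chi_a]\le C\|\Theta\|$, we have $\sum p_a\mathcal D_a\le C(\mathcal D+1)$. The theorem follows, because $\mathcal H$ is convex in $\rho$ and $\mathcal W$ is linear. ∎

## 5. Hyperboundedness

The generator of (1.1) is $\mathcal A+\gamma\mathcal L$, where
$$\mathcal A=v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad \mathcal L=-\nabla_v^*\nabla_v,\qquad \nabla_v^*=(v-\nabla_v)\,\cdot\ .$$

We recall the standard facts at fixed $N$. The energy $\mathsf H=U+|v|^2/2$ satisfies $(\mathcal A+\gamma\mathcal L)\mathsf H\le3N\gamma$, so there is no collision or explosion. Approximation by smooth potentials shows that $M$ is invariant, and that $P_t^*$ is conjugate to $P_t$ by $v\mapsto-v$.

For bounded $h$, Hörmander's theorem shows that $P_t^*h$ is smooth away from collisions for $t>0$. The integrations by parts below are justified by cutoffs $\chi(\mathsf H/\Lambda)$ with $\Lambda\to\infty$. These are annihilated by $\mathcal A$, and their velocity derivatives tend to zero in $L^2(M)$.

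**Moments form a balanced triple.** Write $\langle\cdot\rangle=\int\cdot\,d\Gamma(v)$ and $\hat v=(1,v)$. Let $f(t,x,v)\ge0$ be bounded, symmetric and $T$-periodic, with $f/\langle f\rangle$ bounded above and away from zero. Suppose that
$$(\partial_t+\mathcal A)f=\nabla_v^*(fa)+\sigma .$$
Testing against $\hat v\cdot u(t,x)$ gives (3.1) for
$$\rho\propto\langle f\rangle\mu,\qquad\Theta=\frac{\langle f\,\hat v\otimes\hat v\rangle}{\langle f\rangle},\qquad b=\frac{\langle f\,(0,a)+\sigma\hat v\rangle}{\langle f\rangle}.\tag{5.1}$$

Let $w$ and $\Sigma$ be the mean and covariance of $f\Gamma/\langle f\rangle$. Gaussians maximize entropy at given covariance, so the Gaussian log-Sobolev inequality gives
$$J(\Theta)=|w|^2+J(\Sigma)\le2H\Big(\frac{f\Gamma}{\langle f\rangle}\Big|\Gamma\Big)\le\frac{\langle f|\nabla_v\log f|^2\rangle}{\langle f\rangle}.\tag{5.2}$$

From now on, operator norms are taken on symmetric functions, with respect to $M$.

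**Proposition 7.** There is $p\in(1,2)$, independent of $N$, such that $\|P_1\|_{p\to p'}\le e$, where $p'=p/(p-1)$. Consequently $\|P_{t_0}\|_{2\to4}\le C$ for some $t_0$ independent of $N$.

*Proof.* We interpolate between the forward and backward flows; compare [LL1]. Let $h,k$ be symmetric, bounded above and away from zero, with $\int hP_1k\,dM=1$. Put
$$h_t=P_t^*h,\qquad k_t=P_{1-t}k,\qquad G_t=h_tk_tM.$$
Each $G_t$ is a probability measure, and
$$(\partial_t+\mathcal A)(h_tk_t)=\nabla_v^*(h_tk_ta),\qquad a=\gamma\nabla_v\log(k_t/h_t).$$

Let $A(t)=\int\log h_t\,dG_t$ and $B(t)=\int\log k_t\,dG_t$. Then $H(G_t|M)=A(t)+B(t)$, and
$$A'=-\gamma\int|\nabla_v\log h_t|^2dG_t,\qquad B'=\gamma\int|\nabla_v\log k_t|^2dG_t .$$
Set $S=A(0)+B(1)$ and $s=A(1)+B(0)$. Then $s\le H(G_t|M)$ for all $t$, and $S-s=\int_0^1(B'-A')\,dt$.

Apply (5.1) to $f=\chi(t)h_tk_t$, with $\chi=2\sin^2(\pi t)$ and $\sigma=\chi'h_tk_t$. Since $\chi'^2/\chi$ is bounded, (5.2) gives $\mathbb E(J(\Theta)+|b|^2)\le C(S-s+1)$. Split $H(G_t|M)$ into its position and velocity parts. Theorem 5, Lemma 3(d) and (5.2) give
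$$s\le\int_0^1\chi\, H(G_t|M)\,dt\le\mathcal H+\mathbb EU+\log Z+C(S-s)\le C_1(S-s+1).$$
With $p=1+C_1/(1+C_1)$, this implies $S+s\le pS+1$.

The entropy inequality at times $0$ and $1$ gives
$$pS\le H(G_0|M)+H(G_1|M)+p\log(\|h\|_p\|k\|_p)=S+s+p\log(\|h\|_p\|k\|_p).$$
Hence $\|h\|_p\|k\|_p\ge e^{-1}$. This proves the first claim by duality and density.

Since $|P_1\phi|^q\le P_1|\phi|^q$, we also have $\|P_1\|_{qp\to qp'}\le e$ for all $q\ge1$. Iterating gives the second claim. ∎

## 6. Removing the defect

**Proposition 8.** As $t\to\infty$, $\|P_t^*h-1\|_{L^1(M)}\to0$, uniformly in $N$ and in symmetric $h$ with $\frac12\le h\le\frac32$ and $\int h\,dM=1$.

*Proof.* Write $h_t=P_t^*h$. We have
$$\|h\|_2^2-\|h_t\|_2^2=2\gamma\int_0^t\|\nabla_vh_s\|_2^2\,ds.\tag{6.1}$$

First fix $N$. Miclo's theorem [Mi] states that an ergodic self-adjoint Markov operator that is bounded from $L^2$ to some $L^q$, $q>2$, has a spectral gap. It applies to $P_1P_1^*$ on symmetric functions. Hyperboundedness is Proposition 7.

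For ergodicity, a bounded invariant function has $\nabla_vh_t=0$ for $t<1$, by (6.1). Then $\partial_th+v\cdot\nabla_xh=0$ with $h$ independent of $v$. So $h$ is constant, because the set of configurations without collisions is connected. This proves the claim for each fixed $N$.

If uniformity fails, it therefore fails along a sequence $N\to\infty$, at times tending to infinity. By (6.1), the pigeonhole principle and a time shift, we may assume the following. There is $\delta>0$ such that, for every fixed $T$,
$$\int_0^T\|\nabla_vh_t\|_2^2\,dt\to0,\qquad \liminf\ \inf_{t\le T}\|h_t-1\|_1\ge\delta.\tag{6.2}$$
Fix $\epsilon$ small and $T$ large. Below, $o(1)$ refers to this sequence, and $C$ does not depend on $\epsilon$ or $T$.

*Removing the long-range interaction.* By the tail bound used in Lemma 3(a), $Q^\epsilon$ has exponential tails under $dx$, uniformly in $N$. Choose $\Lambda=\Lambda(\epsilon)$ such that
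$$\big\|(Q^\epsilon+|\nabla Q^\epsilon|^2)1_{Q^\epsilon\ge\Lambda}\big\|_{L^2(dx)}\le\epsilon\qquad\text{for all }N.$$
Put $\chi=e^{\beta\min(Q^\epsilon,\Lambda)}$ and define the probability density
$$\nu\propto\chi\mu\propto \exp\big(-U_\epsilon-\beta(Q^\epsilon-\Lambda)_+\big).$$
Then $\nu\le C_\epsilon\mu$ and $|\nabla\log\chi|\le C_\epsilon$. By Jensen's inequality, the last exponential has integral at least $e^{-\beta\epsilon}$. Lemma 3(d) and $\|U_\epsilon\|_{L^2(dx)}\le C\sqrt\epsilon$ give
$$\|\nu\|_{L^2(dx)}\le C,\qquad H(\nu|dx)\le C\sqrt\epsilon.\tag{6.3}$$

*A periodic triple.* Put
$$c_t=\int\langle h_t\rangle\,d\nu,\qquad \zeta(t)=\sin^2(\pi t/T),\qquad f=c_0+\zeta(t)(h_t-c_0).$$
Then $\frac12\le f\le\frac32$, the function $f$ extends $T$-periodically, and
$$(\partial_t+\mathcal A)f=\gamma\mathcal Lf+\zeta'(h_t-c_0).$$
Formula (5.1) gives a $U$-balanced triple $(\rho_1,\Theta,b_1)$ with
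$$\|\Theta-I\|^2+J(\Theta)\le C\langle|\nabla_vh_t|^2\rangle,\qquad|b_1|\le C\langle|\nabla_vh_t|\rangle+C/T .$$

Reweight by $\chi$ and use (2.2). We obtain a $U_\epsilon$-balanced triple $(\rho,\Theta,b)$ with
$$\rho\propto\langle f\rangle\nu,\qquad b=b_1+(\Theta-I)\nabla\log\chi-\beta1_{Q^\epsilon\ge\Lambda}\nabla Q^\epsilon .$$
Since $\rho\le3\nu$, (6.2) and (6.3) give
$$\mathcal H\le C,\qquad \mathbb EJ(\Theta)=o(1),\qquad\|b\|_{L^2(\rho)}\le C(T^{-1}+\sqrt\epsilon)+o(1).$$
By Cauchy–Schwarz, the $\mathcal U$ terms in Proposition 4 are at most $C\sqrt\epsilon$.

We have $c_t'=\int\langle\nabla_vh_t\rangle\cdot\nabla\log\chi\,d\nu$, so $\sup_{t\le T}|c_t-c_0|=o(1)$. Thus the time marginal of $\rho$ tends to the uniform law. Talagrand's inequality at each fixed time then gives $W_2(\rho,\lambda)\le C+o(1)$. Proposition 4 now yields
$$\mathcal H\le C(T^{-1}+\sqrt\epsilon)+o(1).$$

By Pinsker's inequality and (6.3), both $\rho$ and $\nu$ are close to $1$ in $L^1(\lambda)$. Hence
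$$\int\zeta\,|\langle h_t\rangle-c_0|\,d\lambda\le C(T^{-1}+\sqrt\epsilon)^{1/2}+o(1).$$
Use Cauchy–Schwarz with $\|\mu\|_{L^2(dx)}\le C$, and then the Gaussian Poincaré inequality with (6.2). We get
$$\frac1T\int_0^T\zeta\,\|h_t-c_0\|_{L^1(M)}\,dt\le C(T^{-1}+\sqrt\epsilon)^{1/4}+o(1).$$
Since $\|h_t-1\|_1\le2\|h_t-c_0\|_1$, the left side is at least $\delta/4-o(1)$. This is a contradiction for small $\epsilon$ and large $T$. ∎

**Proof of Theorem 1.** The remaining steps are classical; see [BGL, W].

(a) Let $\Pi\phi=\int\phi\,dM$. Proposition 8 and interpolation give $\|P_t-\Pi\|_{4\to2}\to0$ uniformly in $N$. Compose on both sides with $P_{t_0}$. This gives $\tau$, independent of $N$, such that $\|P_\tau-\Pi\|_{2\to4}\le\frac12$.

Write $\phi=a+\phi_0$ with $a=\Pi\phi$, and put $\psi=P_\tau\phi_0$. Then
$$\int(a+\psi)^4dM\le a^4+8a^2\|\psi\|_2^2+3\|\psi\|_4^4\le(a^2+\|\phi_0\|_2^2)^2 .$$

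(b) Let $h$ be a symmetric probability density with respect to $M$, bounded above and away from zero. Jensen's inequality, the entropy inequality and (a) give
$$\int h_\tau\log h_\tau\,dM=\int h\,P_\tau\log h_\tau\,dM\le\frac12\int h\log\big(P_\tau\sqrt{h_\tau}\big)^4dM\le\frac12\int h\log h\,dM .$$
This extends to all symmetric densities by truncation and lower semicontinuity. Iteration and the monotonicity of entropy give the first estimate.

By the entropy inequality and Lemma 3(d), $H(F_t|m_\infty^{\otimes N})\le2H(F_t|M)+C$. Superadditivity of entropy gives the second estimate.

(c) For $\phi>0$ with $\int\phi^2d\mu=1$, apply Theorem 5 to $(\phi^2\mu,I,2\nabla\log\phi)$. This gives
$$\mathrm{Ent}_\mu(\phi^2)\le C\int|\nabla\phi|^2d\mu+C.$$
For symmetric $\phi(x)$ of mean zero,
$$\tfrac12\|\phi\|_2\le\|\phi-P_\tau\phi\|_2\le\tau\|v\cdot\nabla\phi\|_2=\tau\|\nabla\phi\|_2 .$$
Rothaus' lemma combines these two inequalities into (c). ∎

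## 7. Proof of Theorem 2

In §7.1 and §7.2 we work on a fixed interval $[0,T]$. Constants may depend on $T$ and $f_0$.

### 7.1 The global solution

Let $S_t$ be the free ($E=0$) evolution of densities relative to $m_\infty$. Its Gaussian kernel gives $\|S_t\nabla_v^*\|_{4\to4}\le Ct^{-1/2}$. For $h=f/m_\infty$, equation (1.2) reads
$$h_t=S_th_0+\int_0^tS_{t-s}\nabla_v^*(E_sh_s)\,ds .$$
The map $\varrho\mapsto E$ is Lipschitz from $L^4$ to $L^\infty$. Contraction gives local existence and uniqueness, and continuation as long as $E$ stays bounded. The same uniqueness argument applies to any field law with this Lipschitz property.

We bound $E$ by adapting Bouchut's argument [B] to the torus. The maximum principle and the energy inequality bound $\|f\|_\infty$ and $\int|v|^2f$. Therefore $\|\varrho\|_{5/3}+\|E\|_{15/4}\le C$.

Let $R=1+\sup_{s\le t}\|E_s\|_\infty$. The Feynman–Kac formula gives $f\le Ce^{-c|v|^2}$ for $|v|\ge CR$, up to time $t$.

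Under the free dynamics, the position at time $s$ is $x+\alpha_sv$ plus a Gaussian with density $G_s$. Here $\alpha_s\asymp s$, and the variance is comparable to $s^3$. Thus
$$\varrho_t=\varrho_t^{\rm free}-\int_0^t\alpha_s\,\mathrm{div}(G_s*j_s)\,ds,\qquad j_s(x)=\int(Ef)_{t-s}(x-\alpha_sv,v)\,dv .$$

The function $\tilde\varrho(x)=\int f_{t-s}(x-\alpha_sv,v)\,dv$ satisfies $\|\tilde\varrho\|_{5/3}\le C$ and $\tilde\varrho\le CR^3$. Hölder's inequality on $\{|v|\le CR\}$, together with the periodicity of $E$, gives
$$|j_s|\le C(s^{-1}+R)^{4/5}\tilde\varrho^{11/15}+C.$$

Write $G_s=G*G$ with $G$ Gaussian. Then $\|\nabla^2g*G\|_1\le C\log(2+1/s)$ and $\|G\|_{5/2}\le Cs^{-27/10}$. By Jensen's inequality,
$$R\le C+C\int_0^Ts\log(2+1/s)\,(s^{-1}+R)^{4/5}\min(R^3,s^{-27/10})^{11/15}\,ds\le CR^{13/15}\log(2+R).$$
So $R\le C$, and the solution is global.

### 7.2 The mean-field limit on $[0,T]$

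We use the weighted hierarchy of [BJS], with the conditioning and force truncation of [JW]. We give the proof because [JW] treats the frictionless model.

Put $K_\epsilon=-\beta\nabla g_\epsilon$ and $K^\epsilon=-\beta\nabla g^\epsilon$. Then $\|K_\epsilon\|_{4/3}^4\le C\epsilon$. Choose $\Lambda$, independent of $\epsilon$, such that $\|K^\epsilon*\varrho_t\|_\infty\le\Lambda-1$ on $[0,T]$. Let $\mathsf c:\mathbb R^3\to\mathbb R^3$ be smooth, Lipschitz, bounded by $2\Lambda$, and equal to the identity on the ball of radius $\Lambda$.

Modify (1.1) in two ways.

- Replace the long-range force $K^\epsilon*\pi_x(x_i)$ by its image under $\mathsf c$.
- Condition $f_0^{\otimes N}$ on the event $\{\max_i\Phi_i\le L'\}$.

For large $L'$, this event has probability tending to one. Indeed, with high probability all distances exceed $N^{-3/4}$, and Bernstein's inequality applies to the truncated sums.

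Let
$$M_k=\exp\Big(-\frac\beta N\sum_{i<j\le k}g_\epsilon(x_{ij})\Big)\,m_\infty^{\otimes k},$$
and let $\mathcal A_k$ be the corresponding Liouville operator. Write the $k$-particle marginal of the modified system as $h_kM_k$. Then $h_k(0)\le C^k$, with $C$ independent of $N$ and $\epsilon$. Integrating out the other particles gives
$$(\partial_t+\mathcal A_k)h_k=\gamma\mathcal Lh_k+\sum_{i\le k}\nabla_{v_i}^*\mathsf J_i .$$
Since $M_{k+1}/M_k\le m_\infty$, Hölder's inequality bounds the fluxes by
$$|\mathsf J_i|\le2\Lambda h_k+\|K_\epsilon\|_{4/3}\Big(\int h_{k+1}^4\frac{M_{k+1}}{M_k}\,dx_{k+1}dv_{k+1}\Big)^{1/4}.$$

At fixed $N$, Girsanov's theorem puts $h_k$ in every $L^q(M_k)$ with $q<\infty$. With the cutoffs of §5, we may therefore multiply the equation by $h_k^3$. For $Y_k=\int h_k^4dM_k$ and $Y_{N+1}=0$, this gives
$$Y_k'\le\frac3\gamma\sum_{i\le k}\int h_k^2|\mathsf J_i|^2dM_k\le Ck\,(Y_k+\epsilon Y_{k+1}).$$
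By comparison, $Y_k(t)\le y(t)^k$, where $y'=C(y+\epsilon y^2)$ and $y(0)=C$. Fix $\epsilon$ so small that $y$ stays bounded on $[0,T]$.

The bound for $k=2$ gives $\mathbb E|\nabla g(X_1-X_2)|^{10/9}\le C$. So the empirical measure processes are tight in the space of continuous paths, and the singular force is uniformly integrable. Every limit $\tilde f$ almost surely solves (1.2) weakly, with initial datum $f_0$ and field
$$K_\epsilon*\tilde\varrho+\mathsf c(K^\epsilon*\tilde\varrho),\qquad \tilde\varrho=\int\tilde f\,dv.$$

For continuous compactly supported $\phi\ge0$ and every $k$,
$$\mathbb E\Big(\int\phi\,d\tilde f_t\Big)^k\le y(t)^{k/4}\|\phi\|_{L^{4/3}(m_\infty)}^k .$$
Let $k\to\infty$, for a countable dense set of pairs $(\phi,t)$. It follows that $\sup_{t\le T}\|\tilde f_t/m_\infty\|_{L^4(m_\infty)}\le C$ almost surely.

The solution $f$ also solves the truncated equation. The uniqueness in §7.1 therefore gives $\tilde f=f$. By the choice of $\Lambda$, the truncation is inactive on $[0,T]$ with probability tending to one. Hence the empirical measure of the original system converges in probability to $f$, uniformly on $[0,T]$.

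### 7.3 Conclusion

Since $\log Z=O(1)$, we have $N^{-1}H(f_0^{\otimes N}|M)\to\mathcal F(f_0)$. Superadditivity of entropy, lower semicontinuity and §7.2 give
$$\mathcal F(f_t)\le\liminf_N N^{-1}H(F_t|M).$$
Theorem 1(b) now proves (a).

For (b), consider first $t\ge T$. By (a), Theorem 1(b) with $k=2$, and Pinsker's inequality, both $f_t$ and the empirical measure are close to $m_\infty$. More precisely,
$$\sup_{t\ge T}\mathbb E\Big|\frac1N\sum_i\phi(X_i(t),V_i(t))-\int\phi f_t\Big|\le C_{f_0}\|\phi\|_\infty\big(2^{-T/\tau}+N^{-1}\big)^{1/4},$$
with $C_{f_0}$ independent of $T$. On $[0,T]$ use §7.2. Let $N\to\infty$ and then $T\to\infty$. ∎

## References

- [ADLT] L. Addala, J. Dolbeault, X. Li, M. L. Tayeb, *L²-hypocoercivity and large time asymptotics of the linearized Vlasov–Poisson–Fokker–Planck system*, arXiv:1909.12762.
- [B] F. Bouchut, *Existence and uniqueness of a global smooth solution for the Vlasov–Poisson–Fokker–Planck system in three dimensions*, J. Funct. Anal. 111 (1993).
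- [BGH] F. Baudoin, M. Gordina, D. Herzog, *Gamma calculus beyond Villani and explicit convergence estimates for Langevin dynamics with singular potentials*, Arch. Ration. Mech. Anal. 241 (2021).
- [BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
- [BJS] D. Bresch, P.-E. Jabin, J. Soler, *A new approach to the mean-field limit of Vlasov–Fokker–Planck equations*, Anal. PDE 18 (2025).
- [BM] S. Becker, A. Menegaki, *Spectral gaps for mean-field Coulomb gases*, arXiv:2608.21215.
- [CE] D. Cordero-Erausquin, *Sur le transport de mesures périodiques*, C. R. Acad. Sci. Paris 329 (1999).
- [CLRW] F. Chen, Y. Lin, Z. Ren, S. Wang, *Uniform-in-time propagation of chaos for kinetic mean field Langevin dynamics*, Electron. J. Probab. 29 (2024).
- [FW] X. Feng, Z. Wang, *Modulated Gibbs measure and mean-field limit for 3D Vlasov–Poisson–Fokker–Planck equations*, arXiv:2609.08640.
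- [GLNW] A. Guillin, W. Liu, B. Nectoux, L. Wu, *From one particle to N particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus*, arXiv:2610.35350.
- [GM] A. Guillin, P. Monmarché, *Uniform long-time and propagation of chaos estimates for mean field kinetic particles in non-convex landscapes*, J. Stat. Phys. 185 (2021).
- [HJ] H. J. Hwang, J. Jang, *On the Vlasov–Poisson–Fokker–Planck equation near Maxwellian*, arXiv:1112.5504.
- [HT] F. Hérau, L. Thomann, *On global existence and trend to the equilibrium for the Vlasov–Poisson–Fokker–Planck system with exterior confining potential*, arXiv:1505.01698.
- [JW] N. Jiang, J. Wu, *Quantitative propagation of chaos on arbitrary finite time intervals for the three-dimensional repulsive Vlasov–Poisson–Fokker–Planck equation*, arXiv:2610.40422.
- [LL1] B. Li, J. Lu, *Space-time log-Sobolev inequality and hypocoercive hypercontractivity for underdamped Langevin dynamics*, arXiv:2605.25083.
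- [LL2] B. Li, J. Lu, *Space-time HWI inequalities and the Wasserstein current for kinetic equations*, arXiv:2611.04831.
- [LM] Y. Lu, J. Mattingly, *Geometric ergodicity of Langevin dynamics with Coulomb interactions*, Nonlinearity 33 (2020).
- [Lu] J. Lu, *A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics*, arXiv:2605.01933.
- [Mi] L. Miclo, *On hyperboundedness and spectrum of Markov operators*, Invent. Math. 200 (2015).
- [Mo] P. Monmarché, *Equivalence between N-particle log-Sobolev inequalities and non-linear Łojasiewicz inequalities for a class of mean field systems*, arXiv:2609.06574.
- [P] I. Pinelis, *Optimum bounds for the distributions of martingales in Banach spaces*, Ann. Probab. 22 (1994).
- [R] M. Rosenzweig, *Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale*, arXiv:2608.24863.
- [S] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).
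- [W] F.-Y. Wang, *Hypercontractivity and applications for stochastic Hamiltonian systems*, J. Funct. Anal. 272 (2017).
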